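# An Accelerated Directional Search for Zero-Sum Extensive-Form Games in Nearly Linear Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider two-player zero-sum games of imperfect information with perfect recall, given by a tree with $N$ nodes. The known iterative methods with rate $1/\varepsilon$ pay an additional factor that can be as large as $N$. Sampling methods avoid this factor, but have rate $1/\varepsilon^2$. We propose a randomized accelerated method that computes an $\varepsilon$-equilibrium in expected time $O(N\varepsilon^{-1}\ln^5(N/\varepsilon))$, with no further dependence on the depth or on the number of information sets. The method couples a multiplicative gradient step with an entropic mirror step along one random direction. We also show that a nearly linear time algorithm with a smaller power of $1/\varepsilon$ would beat the conjugate gradient bound for general sparse linear systems.

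## 1. Introduction

Zero-sum games in extensive form are the standard model of sequential competition under hidden information, poker being the best-known example. Their equilibria solve a linear program of the size of the game tree [28]. Large games are nevertheless solved by iterative methods, which have been studied both in learning [30, 4, 16] and in optimization [18, 20, 12].

Formally, a game is a tree with $N\ge2$ nodes and leaf set $\Omega$. Each inner node belongs to chance or to a player $a\in\{1,2\}$, and the nodes of each player are partitioned into information sets. At a leaf $\omega$, player 1 pays $\ell(\omega)\in[0,1]$ to player 2.

A *sequence* of a player is either $\emptyset$ or a pair $(I,c)$, where $I$ is one of her information sets and $c$ is an action at $I$. We assume perfect recall, so the last sequence that she has played is the same at all nodes of $I$. We denote it by $\sigma(I)$, and we denote the last sequence of player $a$ before a leaf $\omega$ by $\sigma_a(\omega)$. A strategy is described by its *realization plan* [28], a function $\mu\ge0$ on sequences with
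$$\mu(\emptyset)=1,\qquad \sum_c\mu(I,c)=\mu(\sigma(I)).$$
Write $\mu^a[\omega]=\mu^a(\sigma_a(\omega))$, and let $p(\omega)$ be the product of the chance probabilities on the path to $\omega$. The play ends at $\omega$ with probability $p(\omega)\mu^1[\omega]\mu^2[\omega]$, so the problem is
$$\min_{\mu^1}\max_{\mu^2}\Big\{L(\mu^1,\mu^2):=\sum_{\omega\in\Omega}p(\omega)\ell(\omega)\mu^1[\omega]\mu^2[\omega]\Big\}.\tag{1.1}$$
A pair of plans is an *$\varepsilon$-equilibrium* if
$$\operatorname{Gap}(\mu^1,\mu^2):=\max_{\nu}L(\mu^1,\nu)-\min_{\nu}L(\nu,\mu^2)\le\varepsilon .$$
We count operations on real numbers, including $\exp$, $\ln$ and drawing a uniform number from $[0,1]$. The notation $\widetilde O$ hides polylogarithmic factors.

If each player moves once without seeing the other's move, (1.1) is a matrix game and can be solved in time $\widetilde O(N/\varepsilon)$ [24, 25]. A long line of work has extended these methods to trees and reduced the size-dependent factor lost in the extension. To the best of our knowledge, the following question has remained open. We answer it affirmatively.

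*Can every zero-sum extensive-form game with perfect recall be solved to accuracy $\varepsilon$ in time $\widetilde O(N/\varepsilon)$?*

### 1.1. Related Work

Let $S$ be the number of sequences, $H$ the depth, and $\Pi$ the number of reduced pure strategies. Each of $S$, $H$ and $\ln\Pi$ can be of order $N$.

Counterfactual regret minimization (CFR) was proposed in [30]. First-order methods with dilated prox-functions were introduced in [18] and improved in [20, 14, 12], and a cyclic block version is given in [8]. The best of these bounds is $\widetilde O(\ln\Pi/\varepsilon)$ passes over the tree. It is shown in [12] that the dilated entropy is nearly optimal among prox-functions for these strategy sets. Methods based on sampled plays need $\widetilde O(\operatorname{poly}(H)S/\varepsilon^2)$ plays [4, 16]. Table 1 compares these results with ours.

| Method | Complexity, $\widetilde O(\cdot)$ | Nearly linear in size | Rate $1/\varepsilon$ or better |
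|---|---|---|---|
| Interior point [9] | $N^{2.38}$ | no | yes |
| CFR [30] | $N\operatorname{poly}(S)/\varepsilon^2$ | no | no |
| Dilated entropy [14, 12] | $N\ln\Pi/\varepsilon$ | no | yes |
| Sampled plays [4, 16] | $\operatorname{poly}(H)S/\varepsilon^2$ plays | for small $H$ | no |
| **This paper** | $N/\varepsilon$ | yes | yes |

*Table 1. Bounds for general games. Sampling remains preferable when the tree is far larger than the number of sequences, and interior point methods when $\varepsilon$ is very small.*

Nearly linear time with rate $1/\varepsilon$ is known for some problems with only one or two levels of structure. These include $\ell_\infty$-regression [26, 27] and pure packing and covering programs [2, 10]. Dense matrix games can be solved faster still [7]. For mixed packing and covering programs, see [29, 5].

Deep games present an additional obstacle. Refereed games with polynomially many rounds capture EXP [15], so approximating (1.1) in polylogarithmic parallel time would give PSPACE $=$ EXP. This suggests looking for a method with many cheap sequential steps.

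Our starting point is the accelerated directional search of Gorbunov, Dvurechensky and Gasnikov [17], designed for derivative-free smooth minimization. They use linear coupling [1] with a gradient step and a mirror step in *different* geometries, both driven by the same random direction. The discrepancy between the geometries then enters their bound through an average over directions rather than through the worst direction. We use the same principle. In [17] the average is controlled by moment bounds on the sphere. Our directions are coordinate vectors drawn from a changing distribution, and the average is controlled by telescoping over time.

Several other ingredients are borrowed.

- The closest algorithm is the packing solver of Allen-Zhu and Orecchia [2], in which a coordinate gradient step pays for the error of a mirror step on a steep penalty.
- Non-uniform sampling and implicit storage of accelerated iterates appear in [22, 3].
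- Coordinate weights that grow with the observed derivatives are in the spirit of [11]. We correct the mirror iterate after a change of weight as in [13].
- Our depth reduction is classical tree contraction [6, 23].
- Hardness based on linear equations follows the approach of [21], and hashing at geometric scales is standard in sketching [19].

### 1.2. Our Contributions

Our main contribution is an algorithm that always returns an $\varepsilon$-equilibrium and has expected running time
$$O\Big(\frac N\varepsilon\ln^5\frac N\varepsilon\Big).\tag{1.2}$$
We first write the equilibrium conditions as $O(N)$ homogeneous inequalities with at most three variables each, in such a way that a relative error of order $\varepsilon/\ln N$ in every inequality is harmless. We then reduce a convex penalty for these inequalities by a method that we call Accelerated Directional Search with Adaptive Rates (ADSAR).

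Our second contribution is a reduction from sparse linear systems to (1.1). It shows that a bound $\widetilde O(N/\varepsilon^{\beta})$ for games gives a bound $\widetilde O(n\kappa^{\beta})$ for sparse $n\times n$ systems with condition number $\kappa$. Conjugate gradients on the normal equations give $\beta=1$, and we know of no such bound with $\beta<1$. This lower bound is conditional. The upper bound (1.2) is not.

**What does the bound (1.2) change?**

1. **Large strategy spaces.** When $\ln\Pi$ is of order $N$, the first-order bound in Table 1 is $N^2/\varepsilon$. We gain a factor of $N$, up to logarithms.
2. **Higher accuracy.** When $S$ is of order $N$, we gain a factor of $1/\varepsilon$ over the sampling bounds, even at constant depth.
3. **Long games.** The bound holds for trees of any depth, with arbitrarily small chance probabilities.

## 2. Algorithm for Extensive-Form Games

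### 2.1. Preliminaries

**Local systems.** Consider inequalities
$$P_j(v)\le Q_j(v),\qquad j=1,\dots,M,\qquad v\in\mathbb R^n_{>0},\tag{2.1}$$
where $P_j$ and $Q_j$ are nonzero linear forms with nonnegative coefficients $P_{ji}$ and $Q_{ji}$. For $K\ge3$, we call the system *$K$-local* if:

1. every inequality contains $O(1)$ variables, and every variable occurs in $O(1)$ inequalities;
2. $n,M\le e^K$, and all nonzero coefficients lie in $[e^{-K},e^K]$;
3. there is a solution $u\in[1,e^K]^n$.

The solution $u$ is used only in the analysis. We set
$$\rho_j(v)=P_j(v)/Q_j(v),\qquad \operatorname{viol}(v)=\max_j\ln\rho_j(v).$$

**Main technical lemma.** The following lemma contains everything that the upper bound needs to know about games. It is proved in Appendix A.

**Lemma 2.1.** *Given a game and $\varepsilon\in(0,1]$, one can construct in time $O(N)$ a $K$-local system and a number $\delta\in(0,1)$ such that*
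$$n,M=O(N),\qquad K=O(\ln(N/\varepsilon)),\qquad 1/\delta=O(\varepsilon^{-1}\ln N).$$
*From any $v>0$ with $\operatorname{viol}(v)\le\delta$, one can compute an $\varepsilon$-equilibrium in time $O(N)$.*

**Penalty function.** For $r\ge2$, let
$$f(v)=\sum_{j=1}^M\frac{P_j(v)^{r+1}}{Q_j(v)^{r}} .$$
Each term is the perspective of $t^{r+1}$ composed with a linear map. Hence $f$ is convex and positively homogeneous of degree one. We have $\nabla f=g^+-g^-$, where
$$g_i^+=(r+1)\sum_jP_{ji}\rho_j^{r},\qquad g_i^-=r\sum_jQ_{ji}\rho_j^{r+1}.$$
Put $w=g^++g^-$, so that $|\nabla_if|\le w_i$. By locality, $\nabla_if(v)$ and $w_i(v)$ can be computed in $O(1)$ operations.

**Entropic proximal setup.** In each coordinate we use the interval $[1,e^K]$ and the Bregman divergence
$$V[z](t)=t\ln(t/z)-t+z\ge0 .$$
The divergence of coordinate $i$ is multiplied by a weight $m_i\ge1$, which grows during the run.

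### 2.2. Accelerated Directional Search with Adaptive Rates

Call a vector $v$ *$r$-good* if $v\in[1,e^{8K}]^n$ and $\operatorname{viol}(v)\le7K/r$. Algorithm 1 attempts to turn an $(r/2)$-good vector into an $r$-good one. Besides the iterates $x_k,y_k,z_k$, it keeps a snapshot $\hat x$, from which it computes the sampling rates $\lambda_i$.

---

**Algorithm 1.** Accelerated Directional Search with Adaptive Rates (ADSAR)

**Input:** a $K$-local system, $r\ge2$, and an $(r/2)$-good vector $v$.

1. Set $\eta=\frac1{8rK}$, $\theta=\frac1{4r}$, $A_0=0$, $y_0=\hat x=e^{-25K}v$ and $z_0=m_0=(1,\dots,1)$.
2. For $k=0,1,\dots$, as long as $A_k<1$, perform steps 3–9.
3. For every $i$, let $\displaystyle\lambda_i=\frac{8z_{k,i}}{\eta\hat x_i}+\frac{3w_i(\hat x)}{m_{k,i}}$.
4. *(Coupling.)* Set
$$\alpha_k=\min\Big\{\frac1{\sum_i\lambda_i},\ 1-A_k,\ \min_i\frac{e^\theta\hat x_i-y_{k,i}}{z_{k,i}}\Big\},\qquad A_{k+1}=A_k+\alpha_k,\qquad x_{k+1}=y_k+\alpha_kz_k .$$
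5. Set $(y_{k+1},z_{k+1},m_{k+1})=(x_{k+1},z_k,m_k)$. Draw a coordinate, choosing $i$ with probability $\alpha_k\lambda_i$. With the remaining probability, draw nothing and go to step 9.
6. *(Mirror step.)* Let $\xi=\nabla_if(x_{k+1})/(\lambda_im_{k,i})$, and let $\tilde z$ be the point of $[1,e^K]$ closest to $z_{k,i}e^{-\xi}$.
7. *(Gradient step.)* Set $y_{k+1,i}=x_{k+1,i}(\tilde z/z_{k,i})^{\eta}$.
8. *(Weight update.)* Set $m_{k+1,i}=m_{k,i}+\eta w_i(x_{k+1})/\lambda_i$ and $z_{k+1,i}=\tilde z^{\,m_{k,i}/m_{k+1,i}}$.
9. *(Refresh.)* For every $l$ with $|\ln(y_{k+1,l}/\hat x_l)|\ge\theta$, set $\hat x_l=y_{k+1,l}$.

**Output:** the last iterate $y_k$.

---

Since $f$ is homogeneous, we do not normalize the iterates. If $x_k$ and $y_k$ are divided by $1+A_k$, step 4 takes the usual form $x_{k+1}=\tau_kz_k+(1-\tau_k)y_k$ with $\tau_k=\alpha_k/(1+A_{k+1})$.

**Theorem 2.2.** *ADSAR stops almost surely and can be implemented in expected time $O(nrK^3)$. Its output is $r$-good with probability at least $1/2$.*

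We first derive the main result from this theorem.

**Corollary 2.3.** *For every two-player zero-sum game with perfect recall, $N$ nodes and payoffs in $[0,1]$, and every $\varepsilon\in(0,1]$, an $\varepsilon$-equilibrium can be computed in expected time $O(N\varepsilon^{-1}\ln^5(N/\varepsilon))$. The output is always correct.*

*Proof.* Construct the system of Lemma 2.1. The all-ones vector is $1$-good, because at this vector $\rho_j\le ne^{2K}\le e^{3K}$.

For $r=2,4,8,\dots$, run ADSAR from the current $(r/2)$-good vector, with independent repetitions, until the output is $r$-good. This condition can be checked in time $O(n)$. By Theorem 2.2, the stage with parameter $r$ has expected cost $O(nrK^3)$.

Stop at the first $r\ge7K/\delta$. The resulting vector has violation at most $\delta$, so it yields an $\varepsilon$-equilibrium. The costs of the stages form a geometric series with sum $O(nK^4/\delta)$, which gives (1.2). ∎

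The proof of Theorem 2.2 has four parts. We establish inequalities for the gradient and the rates, estimate the progress of the gradient step, and estimate the progress of the mirror step. We then combine these estimates and count how often each coordinate is drawn.

Within one iteration we abbreviate $x=x_{k+1}$, $z=z_k$, $m=m_k$ and $\alpha=\alpha_k$. Steps 6 and 8 keep $z_k\in[1,e^K]^n$ and $m_{k,i}\ge1$.

#### 2.2.1. Inequalities for the Gradient and the Rates

**Lemma 2.4.**

*(a) If $|\ln(v_l'/v_l)|\le t$ for all $l$, then each of $g_i^+$, $g_i^-$, $w_i$ changes by a factor in $[e^{-4rt},e^{4rt}]$ when $v$ is replaced by $v'$.*

*(b) For every $v>0$,*
$$\Big\langle\nabla f(v)+\frac1{4r}w(v),\,u\Big\rangle\le e^{5K}.\tag{2.2}$$

*(c) In every iteration $\alpha>0$, and for every $i$,*
$$\frac{4z_i}{\eta x_i}+\frac{w_i(x)}{m_i}\ \le\ \lambda_i\ \le\ \frac{16z_i}{\eta x_i}+\frac{9w_i(x)}{m_i}.\tag{2.3}$$

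*Proof.* **(a)** Each $\rho_j$ changes by a factor in $[e^{-2t},e^{2t}]$, and $2(r+1)\le4r$.

**(b)** Recall that $\theta=1/(4r)$. Since $P_j(u)\le Q_j(u)$, the left side of (2.2) is at most
$$\sum_jQ_j(u)\Big[(1+\theta)(r+1)\rho_j(v)^r-(1-\theta)r\rho_j(v)^{r+1}\Big].$$
As a function of $\rho_j\ge0$, the bracket is maximal at $\rho_j=(1+\theta)/(1-\theta)$. Its value there is
$$(1+\theta)^{r+1}(1-\theta)^{-r}\le\tfrac43e^{1/2}<3 .$$
Also $\sum_jQ_j(u)\le Mne^{2K}\le e^{4K}$, and $3\le e^K$.

**(c)** Step 9 ensures that $|\ln(y_{k,l}/\hat x_l)|<\theta$ for all $l$ at the start of each iteration. Thus $\alpha>0$, and the choice of $\alpha$ gives $|\ln(x_l/\hat x_l)|\le\theta$ for all $l$. Hence $x_i/\hat x_i\in[1/2,2]$. By (a), $w_i(x)/e\le w_i(\hat x)\le e\,w_i(x)$. Substituting both estimates in step 3 gives (2.3). ∎

#### 2.2.2. Progress of the Multiplicative Gradient Step

Suppose that coordinate $i$ is drawn. Put $g=\nabla_if(x)$ and $s=\ln(z_i/\tilde z)$. By (2.3),
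$$|\xi|\le \frac{w_i(x)}{\lambda_im_i}\le1 .$$
Since $z_i\in[1,e^K]$, the number $s$ lies between $0$ and $\xi$. In particular, $|s|\le|\xi|\le1$ and $gs\ge0$.

**Lemma 2.5.** *If coordinate $i$ is drawn, then*
$$f(x)-f(y_{k+1})\ge\frac{2z_igs}{\lambda_i}.\tag{2.4}$$

*Proof.* Let $x(t)$ be obtained from $x$ by multiplying its $i$-th coordinate by $e^{-t}$. Then $y_{k+1}=x(\eta s)$, and
$$f(x)-f(y_{k+1})=x_i\int_0^{\eta s}e^{-t}\,\nabla_if(x(t))\,dt .$$
For $|t|\le\eta|s|$,
$$\big|e^{-t}\nabla_if(x(t))-g\big|\overset{①}{\le}(e^{5r|t|}-1)w_i(x)\overset{②}{\le}10r\eta|\xi|\lambda_im_i=10r\eta|g|\overset{③}{\le}\frac{|g|}2 .$$
Here ① applies Lemma 2.4(a) to $g_i^+$ and $g_i^-$ separately. Step ② uses $5r\eta\le1$, $|s|\le|\xi|$ and $w_i(x)\le\lambda_im_i$. Step ③ uses $K\ge3$.

Since $gs\ge0$, integration gives $f(x)-f(y_{k+1})\ge\eta x_igs/2$. Finally, $\eta x_i\ge4z_i/\lambda_i$ by (2.3). ∎

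#### 2.2.3. Progress of the Weighted Mirror Step

Define
$$W_{k,i}=m_{k,i}\big(V[z_{k,i}](u_i)+Ku_i\big)\ge m_{k,i}.$$

**Lemma 2.6.** *If coordinate $i$ is drawn, then*
$$W_{k+1,i}-W_{k,i}\le\frac1{\lambda_i}\Big(g(u_i-z_i)+2z_igs+\frac{w_i(x)u_i}{4r}\Big).\tag{2.5}$$

*Proof.* We start with step 6. If $\xi>s$, then $\tilde z=1\le u_i$. If $\xi<s$, then $\tilde z=e^K\ge u_i$. In all cases $(\xi-s)(\tilde z-u_i)\le0$. Therefore
$$\xi(\tilde z-u_i)\le s(\tilde z-u_i)=V[z_i](u_i)-V[\tilde z](u_i)-V[z_i](\tilde z),$$
where the equality follows from the definition of $V$. Moreover,
$$\xi(z_i-\tilde z)=\xi z_i(1-e^{-s})\le2z_i\xi s,$$
because $|s|\le1$ and $\xi s\ge0$. Add these two inequalities, drop $V[z_i](\tilde z)\ge0$, and multiply by $m_i$. This gives
$$m_iV[\tilde z](u_i)-m_iV[z_i](u_i)\le\frac{g(u_i-z_i)+2z_igs}{\lambda_i}.\tag{2.6}$$

We turn to step 8, and write $m'=m_{k+1,i}$ and $z'=z_{k+1,i}$. By construction, $m'\ln z'=m_i\ln\tilde z$. Call this number $\vartheta$. The function $t\mapsto te^{\vartheta/t}$ has derivative $e^{\vartheta/t}(1-\vartheta/t)\le1$, so $m'z'-m_i\tilde z\le m'-m_i$. Consequently,
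$$m'V[z'](u_i)-m_iV[\tilde z](u_i)=(m'-m_i)(u_i\ln u_i-u_i)+m'z'-m_i\tilde z\le(m'-m_i)Ku_i,$$
where we used $1\le u_i\le e^K$. Including the term $Ku_i$ in the definition of $W_{k,i}$, step 8 contributes at most
$$2K(m'-m_i)u_i=\frac{w_i(x)u_i}{4r\lambda_i}.$$
Together with (2.6), this proves (2.5). ∎

#### 2.2.4. Proof of Theorem 2.2

The next lemma combines the two steps. Let
$$\Phi_k=f(y_k)+\sum_iW_{k,i}\ge0,$$
and let $\mathbb E_k$ denote expectation conditional on the history before iteration $k$.

**Lemma 2.7.** *In every iteration, $\mathbb E_k\Phi_{k+1}\le\Phi_k+\alpha_ke^{5K}$.*

*Proof.* The quantities $\alpha$, $x$ and $\lambda_i$ are determined by the history. By convexity,
$$f(x)-f(y_k)\le\alpha\langle\nabla f(x),z\rangle .$$
If nothing is drawn, this is the only change of $\Phi$. If $i$ is drawn, the terms $2z_igs/\lambda_i$ in (2.4) and (2.5) cancel, and the further change is at most
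$$\frac1{\lambda_i}\Big(\nabla_if(x)(u_i-z_i)+\frac{w_i(x)u_i}{4r}\Big).$$
Multiplying by the probability $\alpha\lambda_i$ and summing over $i$, we obtain
$$\mathbb E_k\Phi_{k+1}-\Phi_k\le\alpha\Big\langle\nabla f(x)+\frac1{4r}w(x),u\Big\rangle\overset{(2.2)}{\le}\alpha e^{5K}.\qquad∎$$

The ratio $z_i/x_i$ in (2.3) measures the discrepancy between the geometries of the two steps. It can be very large in a single iteration. We now show that its weighted sum over the run is logarithmic, separately for each coordinate.

**Lemma 2.8.** *For every $i$ and every index $T$ reached by the method,*
$$A_T\le y_{T,i}\le e^{2K}m_{T,i},\tag{2.7}$$
$$\sum_{k<T}\frac{\alpha_kz_{k,i}}{x_{k+1,i}}\le\sum_{k<T}\ln\frac{x_{k+1,i}}{y_{k,i}}\le27K+\ln m_{T,i}.\tag{2.8}$$

*Proof.* Let $R_k=y_{k,i}z_{k,i}^{-\eta}$, so that $R_0\in[e^{-25K},1]$. We follow this quantity through one iteration.

- Step 4 multiplies it by $x_{k+1,i}/y_{k,i}$. Equivalently, it adds $\alpha_kz_{k,i}^{1-\eta}\in[\alpha_k,\alpha_ke^K]$.
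- Steps 6 and 7 together leave it unchanged, since $y_{k+1,i}\tilde z^{-\eta}=x_{k+1,i}z_{k,i}^{-\eta}$.
- Step 8 multiplies it by $\tilde z^{\,\eta(1-m_{k,i}/m_{k+1,i})}$. This factor lies in $[1,m_{k+1,i}/m_{k,i}]$, because $0\le\eta\ln\tilde z\le1$ and $1-t\le\ln(1/t)$.

Thus $R_T\ge A_T$ and $R_T/m_{T,i}\le1+e^K$. Since $R_T\le y_{T,i}\le eR_T$ and $e(1+e^K)\le e^{2K}$, we obtain (2.7).

The first inequality in (2.8) is $1-t\le\ln(1/t)$ with $t=y_{k,i}/x_{k+1,i}$. By the three observations above, the middle sum is at most $\ln(R_T/R_0)\le27K+\ln m_{T,i}$. ∎

*Proof of Theorem 2.2.* **Bound on the potential.** Since $v$ is $(r/2)$-good,
$$f(v)=\sum_jP_j(v)\rho_j(v)^r\le Mn\,e^{K}e^{8K}e^{14K}\le e^{25K}.$$
By homogeneity, $f(y_0)\le1$. Hence $\Phi_0\le1+2nKe^K\le e^{5K}$.

Let $T^*\le\infty$ be the number of iterations. Fix an integer $k_0$ and put $T=\min\{T^*,k_0\}$. Each iteration has finitely many outcomes, so all expectations up to time $T$ are finite. Since $\sum_k\alpha_k\le1$, Lemma 2.7 gives
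$$\mathbb E\Phi_T\le2e^{5K},\qquad \mathbb E\ln m_{T,i}\le\ln\mathbb E\Phi_T\le6K.\tag{2.9}$$
The second bound uses $m_{T,i}\le\Phi_T$ and Jensen's inequality.

**Number of draws.** We have $\eta w_i(x)/(\lambda_im_i)\le1$, and $\ln(1+t)\ge t/2$ on $[0,1]$. Therefore
$$\mathbb E_k\ln\frac{m_{k+1,i}}{m_{k,i}}=\alpha\lambda_i\ln\Big(1+\frac{\eta w_i(x)}{\lambda_im_i}\Big)\ge\frac\eta2\cdot\frac{\alpha w_i(x)}{m_i}.$$
Summing over $k<T$ and using (2.9), we get
$$\mathbb E\sum_{k<T}\frac{\alpha_kw_i(x_{k+1})}{m_{k,i}}\le\frac{12K}\eta.\tag{2.10}$$
Let $J_i$ be the number of times that $i$ is drawn in the first $T$ iterations. Its expectation equals the expected sum of the probabilities $\alpha_k\lambda_i$. By (2.3) and (2.8)–(2.10),
$$\mathbb EJ_i\le\frac{16}\eta\cdot33K+9\cdot\frac{12K}\eta=\frac{636K}{\eta}=O(rK^2).$$

**Number of refreshes and iterations.** From one assignment of $\hat x_i$ to the next, $\ln y_{k,i}$ changes by at least $\theta$. A gradient step changes it by at most $\eta$. By (2.8), its total variation is at most $27K+\ln m_{T,i}+\eta J_i$. Thus $\hat x_i$ is refreshed $O(rK)$ times in expectation.

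If an iteration draws nothing, then $\alpha_k<1/\sum_i\lambda_i$. In that case, either the iteration is the last one, or some $y_{k+1,l}$ equals $e^\theta\hat x_l$ and causes a refresh. It follows that $\mathbb ET=O(nrK^2)$.

None of these bounds depends on $k_0$. By monotone convergence they hold for the whole run, and $T^*<\infty$ almost surely.

**Cost of an iteration.** We store $A_k$, $z_k$ and the vector $\bar y=y_k-A_kz_k$. Step 4 then changes only the scalar $A_k$, and any coordinate of $x_{k+1}$ is available in constant time.

The rates $\lambda_i$ are kept in a binary tree of partial sums. The deadlines $(e^\theta\hat x_i-\bar y_i)/z_{k,i}$ are kept in a heap. The last term in the definition of $\alpha_k$ is the smallest deadline minus $A_k$. Step 9 needs to examine only the drawn coordinate and the coordinates whose deadline equals $A_{k+1}$.

By locality, each draw and each refresh changes $O(1)$ rates and deadlines. Each iteration and each refresh therefore costs $O(1+\ln n)=O(K)$. The total expected time is $O(nrK^3)$.

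**Quality of the output.** By (2.9) and Fatou's lemma, $\mathbb E\Phi_{T^*}\le2e^{5K}$. By Markov's inequality, with probability at least $1/2$ we have $\Phi_{T^*}\le4e^{5K}\le e^{6K}$.

Assume this event, and let $y=y_{T^*}$. Since $A_{T^*}=1$ and $m_{T^*,i}\le e^{6K}$, inequality (2.7) gives $y\in[1,e^{8K}]^n$. In particular $Q_j(y)\ge e^{-K}$, so for every $j$,
$$\rho_j(y)^{r+1}\le\frac{f(y)}{Q_j(y)}\le e^{7K}.$$
Hence $y$ is $r$-good. ∎

### 2.3. Conditional Optimality of the Rate

The next theorem shows that a game tree can simulate the Euclidean ball with only logarithmic losses.

**Theorem 2.9.** *Suppose that, for some $\beta>0$, an $\varepsilon$-equilibrium of every game (1.1) can be computed in expected time $\widetilde O(N/\varepsilon^\beta)$. Fix an integer $\Delta$. Let $B\in\mathbb R^{n\times n}$ have at most $\Delta$ nonzero entries in each row and column, and singular values in $[1/\kappa,1]$, where $\kappa$ is given. Then, for every $b$ and $\tau\in(0,1/2]$, a vector $x$ with $\|Bx-b\|_2\le\tau\|b\|_2$ can be computed in expected time $\widetilde O(n\kappa^\beta\ln(1/\tau))$.*

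*Proof.* It suffices to treat $\|b\|_2=1$ and $\tau=1/2$ with success probability $2/3$. Success can be checked in time $O(n)$, and the procedure can then be repeated on the residual.

**Strategy sets.** For each power of two $q\le n$, draw $\lceil\log_2(2n)\rceil$ independent uniform maps $h:\{1,\dots,n\}\to\{1,\dots,q\}$, and write $q_h=q$. There are $R=O(\ln^2(2n))$ maps in total. Call the fibers of $h$ its *cells*.

A given map sends a given set of size $q$ into fewer than $q/8$ cells with probability at most $2^q8^{-q}=4^{-q}$. All maps with $q_h=q$ do so with probability at most $(4n^2)^{-q}$. There are at most $n^q$ such sets, and $\sum_{q\ge1}(4n)^{-q}\le1/3$. So the following holds with probability at least $2/3$: for each $q$, every set of size $q$ meets at least $q/8$ cells of some map with $q_h=q$. Assume this event.

Define the compact convex set
$$\mathcal X=\Big\{\sum_hq_h^{-1/2}\zeta^h:\ \zeta^h\in\mathbb R^n,\ \sum_{i\in C}|\zeta^h_i|\le1\text{ for every cell }C\text{ of }h\Big\}.$$
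For $g\in\mathbb R^n$, let $g^*_q$ be the $q$-th largest of the numbers $|g_i|$. Apply the event to the $q$ largest coordinates of $g$. With $q$ ranging over powers of two,
$$\max_{x\in\mathcal X}\langle g,x\rangle\ge\frac18\sum_q\sqrt q\,g_q^*\ge\frac18\Big(\sum_qq(g_q^*)^2\Big)^{1/2}\ge\frac18\|g\|_2 .\tag{2.11}$$
Thus $\mathcal X$ contains the Euclidean ball of radius $1/8$.

In our game, each player is asked at most one question per play. A question is a map $h$ together with a nonempty cell $C$ of $h$, and the player learns nothing else. She answers with a pair $(i,s)\in C\times\{\pm1\}$ by walking down a fixed balanced binary tree on these pairs. Her information set consists of the question and her position in that tree, so she has perfect recall.

Let $\zeta_i^h$ be the probability of the answer $(i,+1)$ minus that of $(i,-1)$. In this way every strategy defines a point of $\mathcal X$, and every point of $\mathcal X$ arises from a strategy. Denote the points of the two players by
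$$x=\sum_hq_h^{-1/2}\zeta^h,\qquad y=\sum_hq_h^{-1/2}\chi^h .$$

**Payoffs.** Put $b'=b/(8\kappa)$. Chance first chooses one of $R^2+R$ branches uniformly. There is one branch for each ordered pair of maps $(h,h')$ and one for each single map $h'$. All payoffs not specified below are zero.

In the branch $(h,h')$ with $q_h\le q_{h'}$, the play proceeds as follows.

1. Chance picks one of the $q_h$ cells of $h$ uniformly. If it is nonempty, player 1 is asked about it and answers $(i,s)$.
2. Chance picks each $j$ with $B_{ji}\ne0$ with probability $1/\Delta$, and otherwise ends the play.
3. Player 2 is asked about the cell of $h'$ that contains $j$. The play ends as soon as her walk can no longer reach $(j,\pm1)$. If she answers $(j,s')$, player 1 pays $ss'B_{ji}\sqrt{q_h/q_{h'}}$.

If $q_h>q_{h'}$, we use the symmetric branch in which player 2 answers first. In both cases the expected payment is
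$$\Delta^{-1}(q_hq_{h'})^{-1/2}\langle\chi^{h'},B\zeta^h\rangle .$$

In the branch $h'$, chance picks a nonempty cell $C$ with probability $q_{h'}^{-1/2}b'_C$, where $b'_C=\max_{j\in C}|b'_j|$. Cells with $b'_C=0$ are omitted. These probabilities sum to at most $\|b'\|_2\le1$, and with the remaining probability the play ends. Player 2 answers $(j,s')$, and player 1 pays $-s'b'_j/(\Delta b'_C)$. The expected payment is $-\Delta^{-1}q_{h'}^{-1/2}\langle\chi^{h'},b'\rangle$.

All payments lie in $[-1,1]$, and the expected payment in the whole game is
$$\frac{\langle y,Bx-b'\rangle}{\Delta(R^2+R)}.$$
Because the second walk is cut off, each branch has $O(\Delta n\ln(2n))$ nodes. The game therefore has size $\widetilde O(n)$ and can be built in time $\widetilde O(n)$.

**Recovering the solution.** Map the payments affinely to $[0,1]$, and compute an $\varepsilon$-equilibrium with $1/\varepsilon=256\kappa\Delta(R^2+R)$. The point $B^{-1}b'$ has norm at most $1/8$. It thus lies in $\mathcal X$ and guarantees player 1 an expected payment of zero. Hence the computed point $x$ satisfies
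$$\max_{y\in\mathcal X}\langle y,Bx-b'\rangle\le2\varepsilon\Delta(R^2+R)=\frac1{128\kappa}.$$
By (2.11), $\|Bx-b'\|_2\le1/(16\kappa)$. That is, $\|B(8\kappa x)-b\|_2\le1/2$. ∎

### 2.4. Role of the Rates and the Weights

**Role of $\lambda_i$.** The first term in the rate lets the gradient step pay for the error of the mirror step. The second term keeps the mirror step short. A method that updated all coordinates together under these conditions would have its step limited by $\max_i\lambda_i$, which our telescoping argument does not control. With a random direction, each coordinate pays only for its own rate.

**Role of $m_i$.** Suitable weights depend on which inequalities become important during the run, so the method learns them as it goes. Inequality (2.2) leaves room for $m_i$ to grow at the expected speed $\eta w_i$. By (2.10), this speed is enough to keep the second term of the rate small on average.

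## 3. Conclusion

We have shown that zero-sum extensive-form games with perfect recall can be solved to accuracy $\varepsilon$ in expected time $\widetilde O(N/\varepsilon)$, whatever their depth and information structure. The power of $1/\varepsilon$ is optimal among nearly linear time algorithms unless the conjugate gradient bound for sparse linear systems can be improved. We have not optimized the logarithmic factors, analyzed finite precision, or tested the method numerically.

## Appendix A. Proof of Lemma 2.1

**Two formulas for each player.** Fix a player $a$ and a vector $b\in\mathbb R^\Omega_{\ge0}$. For her sequences $\sigma$, define recursively
$$U(\sigma)=\sum_{\omega:\,\sigma_a(\omega)=\sigma}b_\omega+\sum_{I:\,\sigma(I)=\sigma}\max_cU(I,c),$$
$$G(\sigma)=\min\Big\{\min_{\omega:\,\sigma_a(\omega)=\sigma}b_\omega,\ \min_{I:\,\sigma(I)=\sigma}\sum_cG(I,c)\Big\}.$$
For each $\sigma$, at least one of the two index sets is nonempty, since any continuation of the play after $\sigma$ reaches either a leaf or a node of player $a$.

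Put $U_a(b)=U(\emptyset)$ and $G_a(b)=G(\emptyset)$. Both functions are monotone and positively homogeneous. Each is given by a formula in which every $b_\omega$ occurs exactly once. They have the following three properties.

First, backward induction gives $U_a(b)=\max_{\mu^a}\sum_\omega b_\omega\mu^a[\omega]$. Put
$$\pi^1_\omega=p(\omega)\ell(\omega),\qquad \pi^2_\omega=p(\omega)(1-\ell(\omega)).$$
The leaf probabilities sum to one under every pair of plans. Hence, with products of vectors taken entrywise,
$$1+\operatorname{Gap}(\mu^1,\mu^2)=U_2(\pi^1\mu^1[\cdot])+U_1(\pi^2\mu^2[\cdot]).\tag{A.1}$$

Second, if $b=\mu^a[\cdot]$ for a plan $\mu^a$, backward induction gives $G(\sigma)=\mu^a(\sigma)$. In particular,
$$G_a(\mu^a[\cdot])=1.\tag{A.2}$$

Third, any $b>0$ defines a plan, computable in time $O(N)$, by
$$\mu^a(\emptyset)=1,\qquad \mu^a(I,c)=\mu^a(\sigma(I))\,\frac{G(I,c)}{\sum_{c'}G(I,c')}.$$
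Since $G(\sigma(I))\le\sum_{c'}G(I,c')$, induction from the root gives $G_a(b)\mu^a(\sigma)\le G(\sigma)$. Therefore
$$\mu^a[\omega]\le b_\omega/G_a(b)\qquad\text{for all }\omega.\tag{A.3}$$

**The system.** Apply Lemma B.1 to $U_1,U_2,G_1,G_2$. This gives four circuits of size $O(N)$, bounded fan-out, and depth at most $D=O(\ln N)$.

Introduce one variable for each input and each gate of these circuits, and one further variable $t$. Denote the input variables of the circuit for $G_a$ by $b^a_\omega$, and those of the circuit for $U_{3-a}$ by $d^a_\omega$. Denote the output variables by $\bar G_a$ and $\bar U_a$. For a gate $o$ with arguments $o'$ and $o''$, impose the following inequalities.

| Gate | In the circuits for $U_a$ | In the circuits for $G_a$ |
|---|---|---|
| sum | $v_{o'}+v_{o''}\le v_o$ | $v_o\le v_{o'}+v_{o''}$ |
| max or min | $v_{o'}\le v_o,\ v_{o''}\le v_o$ | $v_o\le v_{o'},\ v_o\le v_{o''}$ |
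| copy | $v_{o'}\le v_o$ | $v_o\le v_{o'}$ |

With $\gamma=\varepsilon/(12N)$, add for all $a$ and $\omega$ the inequalities
$$(\pi^a_\omega+\gamma)b^a_\omega\le d^a_\omega,\qquad t\le\bar G_a,\qquad \bar U_1+\bar U_2\le(1+\varepsilon/2)t.\tag{A.4}$$
The resulting system has the form (2.1) with $n,M=O(N)$. Each inequality has at most three variables, each variable occurs $O(1)$ times, and all nonzero coefficients lie in $[\gamma,2]$.

**Existence of a solution.** By the minimax theorem, there are plans $\mu^1_*,\mu^2_*$ with zero gap. Set
$$t=1,\qquad b^a_\omega=\mu^a_*[\omega]+\gamma,\qquad d^a_\omega=(\pi^a_\omega+\gamma)b^a_\omega,$$
and evaluate all gates exactly. Then $\bar G_a\ge1$ by (A.2) and monotonicity. Also $d^a_\omega\le\pi^a_\omega\mu^a_*[\omega]+3\gamma$. Raising every input of $U_a$ by $3\gamma$ raises its value by at most $3\gamma N$, so (A.1) gives
$$\bar U_1+\bar U_2\le1+6\gamma N=1+\varepsilon/2 .$$
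Thus all inequalities hold.

All inputs lie in $[\gamma^2,4]$, so all variables lie in $[\gamma^2,2^{D+2}]$. The system is homogeneous, and we may divide this solution by $\gamma^2$. The system is therefore $K$-local with
$$K=\max\{3,\ \ln n,\ \ln M,\ \ln(2^{D+2}/\gamma^2)\}=O(\ln(N/\varepsilon)).$$

**Recovering an equilibrium.** Let $\delta=\varepsilon/(5(2D+3))$, and let $v>0$ satisfy $\operatorname{viol}(v)\le\delta$. Every inequality then holds up to a factor $e^\delta$. Induction on the depth of a gate gives
$$\bar G_a\le e^{D\delta}G_a(b^a),\qquad U_{3-a}(d^a)\le e^{D\delta}\bar U_{3-a}.$$
Let $\mu^a$ be the plan defined by $b^a$. By (A.3) and the first two inequalities of (A.4),
$$\pi^a_\omega\mu^a[\omega]\le\frac{\pi^a_\omega b^a_\omega}{G_a(b^a)}\le\frac{e^{(D+2)\delta}d^a_\omega}{t}.$$
Now use (A.1), the monotonicity and homogeneity of $U_a$, and the last inequality of (A.4):
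$$1+\operatorname{Gap}(\mu^1,\mu^2)\le e^{(2D+2)\delta}\,\frac{\bar U_1+\bar U_2}{t}\le e^{\varepsilon/5}\Big(1+\frac\varepsilon2\Big)\le\Big(1+\frac\varepsilon4\Big)\Big(1+\frac\varepsilon2\Big)\le1+\varepsilon.\qquad∎$$

## Appendix B. Technical Result on Formula Depth

The following is a version of tree contraction [6, 23]. We include a proof because we need bounded fan-out and no constants.

**Lemma B.1.** *Let $\oplus$ be either $\max$ or $\min$. Consider a formula of size $O(N)$ over the operations $+$ and $\oplus$, in which each input occurs once. In time $O(N)$ one can build an equivalent circuit of size $O(N)$, depth $O(\ln N)$ and fan-out $O(1)$, whose gates are binary $+$, binary $\oplus$, and copies.*

*Proof.* Write the formula as a full binary tree, and add an edge above its root. Each edge will carry a map
$$t\mapsto\phi\oplus(\psi+t),$$
which is applied to the value passing through it. Here $\phi$ and $\psi$ are gates already built, and either may be absent. Initially both are absent on every edge.

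The maps $t\mapsto\phi\oplus t$ and $t\mapsto\psi+t$ belong to this class. The class is closed under composition, because
$$\phi\oplus\big(\psi+(\phi'\oplus(\psi'+t))\big)=\big(\phi\oplus(\psi+\phi')\big)\oplus\big((\psi+\psi')+t\big).$$
Absent terms are omitted, and the whole term $\psi+\phi'$ is omitted if $\phi'$ is absent.

Take an inner node with a leaf child. The value at the top of its upper edge depends on the value of its other child through a composition of three maps in the class. We can therefore delete the node and the leaf, and replace their three edges by one. This requires $O(1)$ new gates. We pass the new labels through fresh copy gates. Each label and each input is then read in only one such contraction, or in the final evaluation, so the fan-out is $O(1)$.

If the current tree has $k\ge2$ leaves, at least $k/2$ inner nodes have a leaf child. At least $k/4$ of these have depths of the same parity. Such nodes share no edges, so all of them can be contracted in one round. The round takes time $O(k)$ and adds $O(1)$ to the depth of the circuit.

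After $O(\ln N)$ rounds and $O(N)$ operations in total, one leaf and one edge remain. Applying the map on that edge to that leaf gives the output. ∎
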